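\documentclass[12pt]{article}

\usepackage{latexsym,amssymb,amsmath}

\newcommand{\Z}{\mathbb Z}

\newtheorem{lem}{Lemma}
\newtheorem{co}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}

\newenvironment{proof}{\noindent\textbf{Proof.}}{\hspace*{\fill}$\Box$\par\medskip}

\begin{document}
\title{Non-Hopfian CAT(0) groups with property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a finite non-positively curved 2-complex whose fundamental
group has Kazhdan's property (T) but is not Hopfian. The same group is
not co-Hopfian and has no proper subgroup of finite index.
\end{abstract}

\section{Introduction}

A group is Hopfian if each of its surjective endomorphisms is injective,
and co-Hopfian if each of its injective endomorphisms is surjective. In
negative curvature these properties are governed by actions on trees.
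If a hyperbolic group has infinitely many conjugacy classes of
endomorphisms, then the argument of Bestvina and Paulin \cite{pau} gives an
action on a real tree with no fixed point. This is where Sela's proof
\cite{sela} that torsion-free hyperbolic groups are Hopfian begins, and
Groves \cite{gro} extended the method to a class of CAT(0) groups with
isolated flats. For a hyperbolic group with Kazhdan's property (T) the
first step is already enough. There is no such action, so two powers of any
surjective endomorphism differ by a conjugation, and this forces the
kernel to be trivial.

Neither non-positive curvature nor property (T) implies the Hopf property
on its own. Wise \cite{wise} gave a non-Hopfian CAT(0) group, using an
endomorphism which squares some of the generators in the manner of
Baumslag and Solitar \cite{bs}. His group is a multiple HNN extension of
$\Z^2$, and all the other non-Hopfian CAT(0) groups that we know of in the
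literature also act on trees without a fixed point.

On the other side, the first non-Hopfian Kazhdan group is due to Ollivier
and Wise \cite{ow}. They make $a\mapsto a^n$, $b\mapsto b^n$ into an
endomorphism by imposing all the iterated images of a set of relators, so
their presentation is infinite, and they asked for a finitely presented
example. De Cornulier \cite{cor} found one, a central quotient of an
$S$-arithmetic group. His endomorphism has finite kernel, and he points out
that he has no such example with infinite kernel, as a torsion-free
one would have. Later results do give infinite kernels: for
$R=\Z[BS(2,3)]$ the Steinberg group ${\rm St}_4(R)$ is finitely presented
\cite{km}, has property (T) \cite{ej} and is non-Hopfian because $R$ is.
However both of these finitely presented groups have torsion and contain
infinitely generated abelian subgroups, so they have no finite classifying
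space and are not CAT(0).

This leaves the question of whether the argument for hyperbolic groups has
a counterpart in non-positive curvature: must a CAT(0) group with property
(T) be Hopfian? As far as we know this was open even with ``CAT(0)'' replaced
by ``having a finite classifying space''. We show in Theorem \ref{main}
that the answer to both is no, already in dimension 2, which is the least
possible. The group that we obtain is also not co-Hopfian and has no
non-trivial finite quotient. CAT(0) Kazhdan groups without finite quotients
were found by Titz Mite and Witzel \cite{tw}, but theirs are simple
and so Hopfian.

Our complexes are made entirely from flat tori. This means that finitely
many relations suffice for every power map on the generators to be an
endomorphism. In Section 2 we describe these complexes, give a criterion for
non-positive curvature and examine the power maps. In Section 3 we build
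a piece which will remove the finite quotients; it is not needed
for any of the other properties. In Section 4 we arrange our tori along an
expander graph to obtain property (T) and prove the theorem.

\section{Non-positively curved complexes from tori}

Let $S$ be a finite set of letters and put $S^{\pm}=S\sqcup S^{-1}$. A
\emph{triple} is an expression $(x,y,z;m)$, where $m\in\{1,2\}$ and
$x,y,z\in S^\pm$ involve three different letters. A \emph{system} $\Sigma$ on
$S$ is a non-empty set of triples in which every letter occurs. Its group is
\[G(\Sigma)=\langle\, S\mid y^mz^m=x,\ z^my^m=x\ \mbox{ for each }
(x,y,z;m)\in\Sigma\,\rangle .\]
As $y^m$ and $z^m$ commute, we have $y^{mn}z^{mn}=x^n=z^{mn}y^{mn}$. Thus for
each $n\geq 1$ there is an endomorphism $\theta_n$ of $G(\Sigma)$ with
$\theta_n(s)=s^n$ for all $s\in S$, and $\theta_k\theta_n=\theta_{kn}$.

We call $\Sigma$ \emph{equilateral} if $m=1$ in every triple. A triangle
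whose boundary reads $efg$, with three different letters, gives the
triple $(g^{-1},e,f;1)$ and so the relators $efg$ and $gfe$.
Relators of this form appear in the presentation of Bestvina--Brady groups by
Dicks and Leary \cite{dl}. They also appear, with generators of finite order,
in the solution groups of linear systems, which Slofstra and Zhang \cite{sz}
study by small cancellation under a girth hypothesis.

Let $X(\Sigma)$ be the presentation complex. We give each edge length 1 and
make each 2-cell a Euclidean triangle with sides $m,m,1$. The link
$L(\Sigma)$ of the single vertex is a metric graph with vertex set $S^\pm$,
where $g$ stands for the initial direction of the oriented edge $g$. The
corners of the two triangles of $(x,y,z;m)$ form a hexagon
\begin{equation}\label{hex}
x,\ y,\ z^{-1},\ x^{-1},\ y^{-1},\ z
\end{equation}
of length $2\pi$, on which each vertex is opposite its inverse. If $m=2$
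then the midpoints of the long sides give four more edges of length $\pi$,
two from $y$ to $y^{-1}$ and two from $z$ to $z^{-1}$. Every edge of
$L(\Sigma)$ has length at least $2\arcsin(1/4)>1/2$, and in an equilateral
system every edge has length $\pi/3$.

We say that $\Sigma$ is \emph{non-positively curved} if each embedded loop
in $L(\Sigma)$ has length at least $2\pi$. By the link condition and the
Cartan--Hadamard theorem (\cite{bh} Chapters II.5 and II.4), the universal
cover of $X(\Sigma)$ is then CAT(0). We will often use the following fact.
\begin{quote}
$(*)$ In a metric graph with no embedded loop shorter than $2\pi$, a locally
injective path of length at most $\pi$ is a shortest path.
\end{quote}
In a non-positively curved system it shows that $s$ and $s^{-1}$ are at
distance $\pi$. Hence each letter is a closed local geodesic and has infinite
order.

A single triple is non-positively curved. Indeed an embedded loop other than
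the hexagon either contains two edges of length $\pi$, or consists of one
such edge and half of the hexagon. Larger systems will be assembled by the
next lemma.

\begin{lem}\label{glue}
Suppose that the triples of $\Sigma$ are partitioned into sets called
blocks, and its letters into sets called ports, in such a way that
\begin{itemize}
\item[(a)] each block is a non-positively curved system on the letters
that it uses;
\item[(b)] in the link of each block, distinct vertices whose letters lie in
the same port are at distance at least $\pi$.
\end{itemize}
Let $\Omega$ be the bipartite graph in which each block is joined, by one
edge, to every port from which it uses a letter. Suppose that $L(\Sigma)$ has
an embedded loop $\gamma$ shorter than $2\pi$. Then $\Omega$ has a cycle
containing at most 12 blocks.

If moreover $\Sigma$ is equilateral and every cycle of $\Omega$ contains at
least 5 blocks, then $\gamma$ has exactly 5 edges, and the ports of its
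vertices and the blocks of its edges form a cycle of $\Omega$.
\end{lem}
\begin{proof}
Each edge of $L(\Sigma)$ comes from one block, and by (a) the edges of $\gamma$
do not all come from the same one. Cut $\gamma$ into maximal arcs
$\gamma_1,\ldots,\gamma_k$ each coming from a single block, so that $k\geq2$
and the two ends of each arc are distinct. Call an arc long if its ends lie in
the same port. By (b) there is at most one long arc, and if there is one we
number it last.

The arcs which are not long trace a non-trivial walk in $\Omega$ that begins
and ends at the same port. It does not backtrack at a block, because these
arcs are not long, nor at an intermediate port, because the arcs are maximal.
So it contains a cycle. There are at most 12 arcs since $13/2>2\pi$, which
gives the first claim. In the equilateral case $\gamma$ has at most 5 edges.
If the cycle has at least 5 blocks then each edge must be an arc which is not
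long, and the cycle is the whole walk.
\end{proof}

When every port is a single letter, (b) follows from (a). We now turn to the
power maps.

\begin{prop}\label{power}
Let $\Sigma$ be a non-positively curved system.
\begin{itemize}
\item[(i)] If $\Sigma$ contains a triple $(x,y,z;2)$ then $[y,z]$ is a
non-trivial element of the kernel of $\theta_2$.
\item[(ii)] If $n\geq 3$ is odd then $\theta_n$ is injective but not
surjective.
\end{itemize}
\end{prop}
\begin{proof}
Write $X=X(\Sigma)$ and let $o$ be the base vertex of its universal cover.

(i) We have $\theta_2([y,z])=[y^2,z^2]=1$. In the triangle with corners
$o,y^2o,xo$, the midpoints $yo$ and $y^2zo$ of the long sides are joined by a
segment of length $1/2$. Hence $d(o,yzo)\leq 1/2$. If $y$ and $z$ commuted
then $x=(yz)^2$, so that $d(yzo,xo)\leq 1/2$ as well. But the edge from $o$ to
$xo$ is the unique geodesic between its ends and has length 1. So the vertex
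$yzo$ would be the midpoint of this edge, which is absurd.

(ii) The two triangles of a triple tile the Euclidean plane by translations,
and this tiling maps to $X$. Define $f\colon X\to X$ on a triangle $T$ by
expanding it by the factor $n$ about a corner and mapping the resulting tiled
triangle $nT$ to $X$. On each edge this is the map wrapping $n$ times at
constant speed, so $f$ is well defined and induces $\theta_n$. Every
tile of $nT$ with a side on the boundary of $nT$ is a translate of $T$.

We claim that $f$ takes local geodesics to local geodesics. Each corner of
$nT$ is the corresponding corner of a translate of $T$. As $n$ is odd, the
midpoint of each side of $nT$ is the midpoint of the corresponding side of a
translate of $T$. Hence $f$ induces the identity on $L(\Sigma)$, and the claim
holds at the vertex.

The link of any other point of $X$ has diameter $\pi$. So by $(*)$ it is
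enough to show that $f$ is locally injective on this link. This amounts to
saying that, along each edge of the subdivision of $X$ into tiles, different
half-discs have different images. For an edge inside some $nT$ this holds because
the two tiles on it are copies of different triangles. Otherwise the edge is
the $j$th of the $n$ parts of an edge $s$ of $X$, where $0\leq j<n$, and the
half-discs correspond to the occurrences of $s^{\pm1}$ in the relators. Now
$f$ takes an occurrence in $T$ to an occurrence in $T$. If $T$ has two of
them then they make up one side $s^2$, and on numbering them $i=0,1$ we find that
occurrence $i$ goes to occurrence $ni+j$ modulo 2. These are different as $n$
is odd, proving the claim.

Local geodesics in a CAT(0) space are geodesics, so the lift of $f$ fixing $o$
multiplies all distances by $n$. Thus $d(o,\theta_n(g)o)=n\,d(o,go)$ for all
$g\in G(\Sigma)$. It follows that $\theta_n$ is injective, and that its image
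omits any $g\neq1$ for which $d(o,go)$ is least.
\end{proof}

\section{Removing the finite quotients}

Our aim in this section is a non-positively curved system with a letter whose
square dies in every finite quotient. We get there by comparing the orders of
conjugate elements in a finite group, as is done for certain tubular groups in
\cite{but}, and by doubling along a subgroup which is not separable.

By a \emph{triangle complex} we will mean a finite connected simplicial
2-complex in which every edge lies in a triangle and every vertex link has
girth at least 6. All triangles in this section are equilateral, so we
measure distances in links by counting edges, with 3 in place of $\pi$. By
$(*)$, if two vertices in a graph of girth at least 6 are joined by an
embedded path of 3 edges, then adding a new path of 3 edges between them keeps
the girth at least 6.

\begin{lem}\label{odd}
There is a triangle complex $K_0$ with an embedded cycle
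$a_0,\ldots,a_{N-1}$, indexed modulo $N\geq3$, such that $a_{j-1}$ and $a_{j+1}$
are at distance 3 in the link of $a_j$ for all $j$, and such that this cycle
has odd order in every finite quotient of $\pi_1(K_0)$.
\end{lem}
\begin{proof}
Orient the edges of an icosahedron and use them as letters, so that each face
gives a triple with $m=1$. Choose six disjoint edges $c_1,\ldots,c_5,p$; these
cover the twelve vertices. For each $i$, replace $c_i$ by $c_i^{-1}$ in just
one of the two faces containing it. Replace $p$ by a new letter $q$ in just one
of its two faces. Finally add a new letter $a$ and the triple $(a,p,q^{-1};1)$.
Call the resulting system $\Sigma_0$.

Cutting the icosahedron along the six edges gives a sphere with six holes,
which maps to $X(\Sigma_0)$ with boundary words $c_1^2,\ldots,c_5^2$ and
$pq^{-1}$. So $a=pq^{-1}$ lies in the normal closure of the $c_i^2$.
On applying $\theta_n$ we obtain
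\begin{equation}\label{half}
a^n\in\langle\langle\, c_1^{2n},\ldots,c_5^{2n}\,\rangle\rangle
\qquad\mbox{for all }n\geq 1.
\end{equation}

To see that $\Sigma_0$ is non-positively curved we use Lemma \ref{glue}, with
single triples as blocks and single letters as ports. Each letter other than
$a$ lies in two triples. Regarding it as an edge between them, and ignoring
$a$, turns $\Omega$ into the graph of the dodecahedron with the edge dual to $p$
subdivided. So every cycle has at least 5 blocks, and one with exactly 5
consists of the faces round a vertex $v$ of the icosahedron which is not on
$p$. Let $g_1,\ldots,g_5$ be the edges at $v$ in cyclic order, oriented away
from $v$. By (\ref{hex}), before our alterations the face between $g_j$ and
$g_{j+1}$ joined $g_j$ to $g_{j+1}$ and $g_j^{-1}$ to $g_{j+1}^{-1}$ in the
link, and gave no other edge between these two letters. Exactly one $g_j$ has
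been inverted, in exactly one face. Hence a path of 5 edges which passes
through these faces in turn, starting at $g_1^{\pm1}$, ends at $g_1^{\mp1}$. So
there is no loop $\gamma$ as in the lemma.

Next, for each $i$, attach to $X(\Sigma_0)$ an annulus made of two equilateral
triangles, with one end on $c_i$ and the other on $a$. This adds to the link a
new path of 3 edges from $c_i$ to $c_i^{-1}$ and another from $a$ to $a^{-1}$,
so the girth is still at least 6. Now every $c_i$ is conjugate to $a$. If $a$
had even order $2n$ in a finite quotient then all the $c_i^{2n}$ would be
trivial there, and so would $a^n$ by (\ref{half}). Thus the order is odd.

Finally divide each triangle into $N^2$ equilateral triangles, and rescale so
that edges have length 1. The link of a new vertex consists of paths of 3
edges with common ends. As edges in the CAT(0) universal cover are geodesics,
an edge with equal ends or a pair of edges with the same ends would be an
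essential loop of length at most 2, and for large $N$ there is none. Two
triangles with the same vertices would then give a cycle of length 2 in a link.
So the complex $K_0$ obtained is simplicial, and the edge $a$ has become the
required cycle.
\end{proof}

Any triangle complex $K$ gives an equilateral system $\Sigma(K)$, with a letter
for each edge and a triple for each triangle. Reading edge paths gives a
homomorphism $\pi_1(K)\to G(\Sigma(K))$. This is the construction of \cite{dl},
and its curvature is studied by Crisp in \cite{cri}. We write $(u,v)$ for the
edge oriented from $u$ to $v$.

\begin{lem}\label{double}
The system $\Sigma(K)$ is non-positively curved. Moreover if $e=(u,v)$ and
$f=(v,w)$, where $u$ and $w$ are not adjacent in $K$ and are at distance 3 in
the link of $v$, then any two of $e,e^{-1},f,f^{-1}$ are at distance at least
3 in $L(\Sigma(K))$.
\end{lem}
\begin{proof}
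By (\ref{hex}), the edges of $L(\Sigma(K))$ join $(u,v)$ to $(u,v')$ and
$(v,u)$ to $(v',u)$ whenever $\{u,v,v'\}$ is a triangle. So each step in this
graph changes one coordinate, and a path on which one coordinate is constant
is a path in the link of that vertex of $K$.

Take an embedded loop with at most 5 edges. Both coordinates must change, so
each changes at least twice and one of them, say the first, changes exactly
twice. Let it take the values $u$ and $u'$, changing when the second
coordinate is $v$ and when it is $v'$. Then $v\neq v'$ as the loop is embedded.
The other steps, at most three in number, form a path from $v$ to $v'$ in the link
of $u$ and another in the link of $u'$. One of these, say the former, is a
single edge. But then $v,v',u'$ is a cycle of length 3 in the link of $u$, a
contradiction.

For the second part, inverse vertices are at distance 3 by $(*)$. As
swapping the coordinates is an automorphism of the graph, only two other pairs
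need checking. A path of at most 2 edges from $(v,u)$ to $(v,w)$ would have
constant first coordinate, so would lie in the link of $v$. One from $(u,v)$ to
$(v,w)$ would have to pass through $(u,w)$. Both are excluded by hypothesis.
\end{proof}

\begin{prop}\label{kill}
There is a non-positively curved system $\Phi$ with a letter whose square is
trivial in every finite quotient of $G(\Phi)$.
\end{prop}
\begin{proof}
Add to $K_0$ new vertices $b_j$, for $j$ modulo $2N$, together with the
triangles $\{a_j,a_{j+1},b_j\}$ and $\{b_j,b_{j+1},a_{j+1}\}$. This attaches
an annulus with one end wrapped twice round our cycle; let $\beta$ be the loop
$b_0,b_1,\ldots,b_0$ at its other end. The link of $a_j$ gains the two paths
\[a_{j-1},\,b_{j-1},\,b_j,\,a_{j+1}\qquad\mbox{and}\qquad
a_{j-1},\,b_{N+j-1},\,b_{N+j},\,a_{j+1},\]
and the link of $b_j$ is the path $b_{j-1},a_j,a_{j+1},b_{j+1}$. Hence the
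double $K$ of this complex along $\beta$ is a triangle complex. We use primes
for the second copy.

Put $e=(b_0,a_0)$ and $f=(a_0,b_{N-1})$. The vertices $b_0$ and $b_{N-1}$ are not
adjacent, and they are opposite on the hexagon formed by the two new paths in
the link of $a_0$. So the second part of Lemma \ref{double} applies to $e,f$
and equally to $e',f'$.

Let $\sigma$ be the path $b_0,b_1,\ldots,b_{N-1}$ and consider the loops
$c=\sigma(ef)^{-1}$ and $c'=\sigma(e'f')^{-1}$ in $\pi_1(K,b_0)$. Pushing
across the annulus, we see that $c$ is the loop which runs along $e$, once
round the cycle of Lemma \ref{odd} and back along $e$, and that $c^2=\beta$.
Likewise $c'^2=\beta$. In any finite quotient $c$ and $c'$ have odd order and
equal squares, so they are equal. Consequently $ef=e'f'$ in every finite
quotient of $G(\Sigma(K))$.

Now take six copies of $\Sigma(K)$, numbered $i=0,\ldots,5$. In copy $i$
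rename $e,f,e',f'$ as $e_i,f_i,e_{i+1},f_{i+1}$, where we set $e_6=e_0^{-1}$ and
$f_6=f_0$, and keep all other letters distinct. Let $\Phi$ be the union. We apply Lemma
\ref{glue} with the copies as blocks, and with the pairs $\{e_i,f_i\}$ and the
remaining single letters as ports. Its hypotheses hold by Lemma \ref{double},
and the only cycle of $\Omega$ has 6 blocks. As $\Phi$ is equilateral, it is
non-positively curved. In a finite quotient of $G(\Phi)$ we have
\[e_0f_0=e_1f_1=\cdots=e_6f_6=e_0^{-1}f_0,\]
and so $e_0^2=1$.
\end{proof}

\section{A Kazhdan group from an expander}

We obtain property (T) by a variant of the spectral criterion of \.Zuk
\cite{zuk} and of Ballmann and \'Swi\c{a}tkowski \cite{bsw}. It asks for expansion
at only one corner of some of the triangles, which leaves us free to choose the
opposite sides.

\begin{prop}\label{T}
Let $\Gamma$ be a $d$-regular simple graph on $S$ whose adjacency eigenvalues,
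apart from a simple eigenvalue $d$, have absolute value at most $\lambda$. Let
$\Sigma$ be a system on $S$ which contains, for each edge $\{y,z\}$ of $\Gamma$,
a triple $(x,y,z;1)$ with $x\in S$. Suppose that each letter serves as $x$ for
at most $D$ edges, where $D<d-\lambda$. Then $G(\Sigma)$ has property (T).
\end{prop}
\begin{proof}
Put $n=|S|$ and take a unitary representation of $G(\Sigma)$ with no non-zero
invariant vector. For a vector $\xi$ set
\[\eta=\frac1{2n}\sum_{g\in S^\pm}g\xi,\qquad \Delta\xi=\xi-\eta,\qquad
E=\frac1{2n}\sum_{g\in S^\pm}\|g\xi-\xi\|^2=2\langle\Delta\xi,\xi\rangle .\]
Thus $\Delta$ is a positive operator with trivial kernel.

Let $\Lambda$ be the graph on $S^\pm$ in which each edge $\{y,z\}$ of $\Gamma$
gives the two edges $\{y^{-1},z\}$ and $\{z^{-1},y\}$. This is the bipartite
double of $\Gamma$, so its second largest eigenvalue is at most $\lambda$. The
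Poincar\'e inequality for the function $g\mapsto g\xi$ therefore reads
\[\sum_{\{g,h\}\in\Lambda}\|g\xi-h\xi\|^2\ \geq\ (d-\lambda)
\sum_{g\in S^\pm}\|g\xi-\eta\|^2\ =\ 2n(d-\lambda)(E-\|\Delta\xi\|^2).\]
As $yz=x=zy$, both $\|y^{-1}\xi-z\xi\|$ and $\|z^{-1}\xi-y\xi\|$ equal
$\|\xi-x\xi\|$. So the left hand side is at most
$2D\sum_{s\in S}\|s\xi-\xi\|^2=2nDE$. Rearranging gives
\[\|\Delta\xi\|^2\geq \kappa\langle\Delta\xi,\xi\rangle,\qquad\mbox{where }\
\kappa=2\Bigl(1-\frac D{d-\lambda}\Bigr)>0.\]
Hence the spectrum of $\Delta$ misses $(0,\kappa)$. It also misses 0, since an
isolated point of the spectrum is an eigenvalue. So $E\geq2\kappa\|\xi\|^2$ for
all $\xi$, and the representation does not have almost invariant vectors.
\end{proof}

For $\Gamma$ we use the graphs of Lubotzky, Phillips and Sarnak \cite{lps}.
Let $p$ and $q$ be primes congruent to 1 modulo 4, with $q$ large compared
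with $p$ and with $p$ a square modulo $q$. They construct a connected
non-bipartite $(p+1)$-regular graph on $q(q^2-1)/2$ vertices, of girth at least
$2\log_pq$, all of whose eigenvalues other than $p+1$ have absolute value at
most $2\sqrt p$. On taking $p=29$ and $q\equiv1$ modulo 116, we get arbitrarily
large graphs of girth at least 13 with $d=30$ and $\lambda=11$.

\begin{thm}\label{main}
There is a finite non-positively curved piecewise Euclidean 2-complex whose
fundamental group $G$ has property (T), has no proper subgroup of finite index,
and is neither Hopfian nor co-Hopfian. More precisely $G=G(\Sigma)$ for a
system $\Sigma$ such that $\theta_n$ is injective if and only if $n$ is odd,
and is surjective if and only if $n$ is a power of 2.
\end{thm}
\begin{proof}
Let $k$ be the number of letters of the system $\Phi$ in Proposition
\ref{kill}, and call the letter given by that proposition distinguished. Take
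a large graph $\Gamma$ as above, with vertex set $S$. Our system $\Sigma$ on
$S$ will consist of the following blocks:
\begin{itemize}
\item[(A)] for each edge $\{y,z\}$ of $\Gamma$, a triple $(x,y,z;1)$;
\item[(B)] for each $x\in S$, a triple $(x,y,z;2)$;
\item[(C)] for each $s\in S$, a copy of $\Phi$ with distinguished letter $s$.
\end{itemize}
We still have to choose from $S$ the letter $x$ in (A), the letters $y,z$ in (B)
and the other $k-1$ letters in (C).

Let the ports be single letters. Before any choice is made, the graph $\Omega$
of Lemma \ref{glue} is the barycentric subdivision of $\Gamma$ with two leaves
attached at each letter, so it has girth at least 26. Each choice adds one edge
to $\Omega$, and we make the choices one at a time. There are $15|S|$ of them in
(A), and for these we allow each letter to be chosen at most 16 times. There are
$(k+1)|S|$ in (B) and (C) together, and for these we allow each letter to be chosen
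at most $2(k+1)$ times. Thus at least $|S|/16$ letters are allowed at every stage,
while the degrees in $\Omega$ are bounded in terms of $k$ alone. So if $|S|$ is large
enough, some allowed letter is at distance at least 25 from the block being
filled in, and we choose it. This keeps the letters within each block distinct
and keeps the girth of $\Omega$ at least 26.

At the end every cycle of $\Omega$ has at least 13 blocks, so $\Sigma$ is
non-positively curved by Lemma \ref{glue}. Put $G=G(\Sigma)$. By (A) and
Proposition \ref{T}, with $D=16<30-11$, this group has property (T). In a
finite quotient of $G$ every letter has trivial square by (C), and so every
letter $x=y^2z^2$ is trivial by (B). Hence $G$ has no proper subgroup of finite
index.

By (B) again, each letter $x=\theta_2(yz)$ is in the image of $\theta_2$. So
$\theta_2$ is surjective, and it is not injective by Proposition \ref{power}
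(i). For general $n$, write $n=2^jr$ with $r$ odd. Then
$\theta_n=\theta_r\theta_2^j$ has the same image as $\theta_r$, and it is not
injective if $j>0$. The remaining claims now follow from Proposition
\ref{power} (ii).
\end{proof}

As $X(\Sigma)$ is aspherical, we also have an answer to the second question in
the introduction.

\begin{co}
There are infinitely many non-Hopfian Kazhdan groups with a finite
2-dimensional classifying space. They are torsion-free, so each has a
surjective endomorphism with infinite kernel.
\end{co}
\begin{proof}
The Euler characteristic of the group in Theorem \ref{main} is
$1-|S|+2|\Sigma|$, which exceeds $|S|$. So we get infinitely many isomorphism
types as $\Gamma$ grows.
\end{proof}

By property (T), these groups fix a point whenever they act on a tree or on a
finite dimensional CAT(0) cube complex \cite{nr}. Since finitely generated
linear groups are residually finite, they also have no non-trivial finite
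dimensional representation over any field.

Finally we note that this method cannot do without the triangles with sides
$2,2,1$. The proof of Proposition \ref{power} (ii) needs $n$ to be odd only for
triples with $m=2$, so in a non-positively curved equilateral system every
$\theta_n$ is injective. We do not know whether the fundamental group of a
triangle complex, in the sense of Section 3, can be non-Hopfian.

\begin{thebibliography}{99}

\bibitem{bsw} W.\,Ballmann and J.\,\'Swi\c{a}tkowski, \emph{On
$L^2$-cohomology and property (T) for automorphism groups of polyhedral cell
complexes}, Geom. Funct. Anal. {\bf 7} (1997), 615--645.

\bibitem{bs} G.\,Baumslag and D.\,Solitar, \emph{Some two-generator
one-relator non-Hopfian groups}, Bull. Amer. Math. Soc. {\bf 68} (1962),
199--201.

\bibitem{bh} M.\,R.\,Bridson and A.\,Haefliger, \emph{Metric spaces of
non-positive curvature}, Springer, 1999.

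\bibitem{but} J.\,O.\,Button, \emph{Tubular groups, 1-relator groups and non
positive curvature}, arXiv preprint, 2017.

\bibitem{cor} Y.\,de Cornulier, \emph{Finitely presentable, non-Hopfian groups
with Kazhdan's Property (T) and infinite outer automorphism group}, Proc. Amer.
Math. Soc. {\bf 135} (2007), 951--959; erratum, {\bf 139} (2011), 383--384.

\bibitem{cri} J.\,Crisp, \emph{On the CAT(0) dimension of 2-dimensional
Bestvina--Brady groups}, Algebr. Geom. Topol. {\bf 2} (2002), 921--936.

\bibitem{dl} W.\,Dicks and I.\,J.\,Leary, \emph{Presentations for subgroups of
Artin groups}, Proc. Amer. Math. Soc. {\bf 127} (1999), 343--348.

\bibitem{ej} M.\,Ershov and A.\,Jaikin-Zapirain, \emph{Property (T) for
noncommutative universal lattices}, Invent. Math. {\bf 179} (2010), 303--347.

\bibitem{gro} D.\,Groves, \emph{Limits of (certain) CAT(0) groups, II: The Hopf
property and the shortening argument}, arXiv:math/0408080.

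\bibitem{km} S.\,Krsti\'c and J.\,McCool, \emph{Presenting
$GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra {\bf 141} (1999), 175--183.

\bibitem{lps} A.\,Lubotzky, R.\,Phillips and P.\,Sarnak, \emph{Ramanujan
graphs}, Combinatorica {\bf 8} (1988), 261--277.

\bibitem{nr} G.\,Niblo and L.\,Reeves, \emph{Groups acting on CAT(0) cube
complexes}, Geom. Topol. {\bf 1} (1997), 1--7.

\bibitem{ow} Y.\,Ollivier and D.\,T.\,Wise, \emph{Kazhdan groups with infinite
outer automorphism group}, Trans. Amer. Math. Soc. {\bf 359} (2007),
1959--1976.

\bibitem{pau} F.\,Paulin, \emph{Outer automorphisms of hyperbolic groups and
small actions on $\mathbb R$-trees}, in Arboreal group theory, Springer, 1991,
331--343.

\bibitem{sela} Z.\,Sela, \emph{Endomorphisms of hyperbolic groups I: The Hopf
property}, Topology {\bf 38} (1999), 301--321.

\bibitem{sz} W.\,Slofstra and L.-M.\,Zhang, \emph{Operator solutions of linear
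systems and small cancellation}, arXiv:2412.10305.

\bibitem{tw} T.\,Titz Mite and S.\,Witzel, \emph{Non-residually finite
$\tilde C_2$-lattices}, arXiv preprint, 2025.

\bibitem{wise} D.\,T.\,Wise, \emph{A non-Hopfian automatic group}, J. Algebra
{\bf 180} (1996), 845--847.

\bibitem{zuk} A.\,\.Zuk, \emph{Property (T) and Kazhdan constants for discrete
groups}, Geom. Funct. Anal. {\bf 13} (2003), 643--670.

\end{thebibliography}

\end{document}
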